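\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\Tree}{\mathcal{T}}
\newcommand{\Core}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Inf}{\operatorname{Inf}}

\begin{document}
\title{The $e$-cutoff is a computational threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $e$-cutoff of Karp and Sipser is the bifurcation at which the fixed point of an exponential map stops being a global attractor. We prove that it is also the point at which an optimization problem becomes hard. An adversary chooses a graph of maximum degree $\Delta$, every edge is kept with probability $\lambda/\Delta$, and we look for a maximum independent set of the resulting graph. If $\lambda<e$ and $\Delta$ is large, such a set can be found exactly in polynomial time, with high probability, whatever the adversary does. If $\lambda>e$, there is no polynomial time approximation scheme unless $\mathrm{NP}=\mathrm{RP}$. For graphs of large girth we find the threshold at every fixed $\Delta$. The same results hold for exponential vertex weights, with $2e$ in place of $e$. In particular the maximum weight independent set problem with independent exponential weights is exactly solvable on graphs of large girth and maximum degree four, and is hard to approximate at maximum degree five.
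\end{abstract}

\section{Introduction}\label{sec:Intr}
An optimization problem with random data is often governed by a recursion on a tree. While the recursion has a globally attracting fixed point, distant parts of an instance decouple and the optimum can be computed from local information. When the fixed point loses its stability, this way of computing breaks down. One would like to know whether \emph{every} efficient way of computing breaks down at the same moment.

For approximate counting the answer is positive. The uniqueness threshold of the hard-core model on the regular tree separates the tractable from the intractable cases \cite{Weitz,Sly,SlySun}. We know of no such theorem for optimization with random data, although the bifurcations in question have been known for a long time. The oldest is the \emph{$e$-cutoff} of Karp and Sipser \cite{KS}, which Gamarnik, Nowicki and \'Swirszcz \cite{GNS1} studied as a property of the exponential linear map in a functional space. In this paper we prove that the $e$-cutoff, and its analogues at finite degree, are thresholds of computational complexity for independent sets.

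\subsection*{Definitions and main result}
Let $H$ be a graph with $n$ vertices and maximum degree at most $\Delta\ge3$, called the \emph{host}, and let $r\in(0,1]$ be rational. The \emph{sample} $G$ is obtained by keeping every edge of $H$ independently with probability $r$ and giving the vertices independent weights $w_v$ with law $\mu$. We treat two laws:
\[
\text{\emph{unit weights}, }\mu=\delta_1,\ \kappa=1;\qquad
\text{\emph{exponential weights}, }d\mu=e^{-x}dx,\ \kappa=\tfrac12 .
\]
We write $\alpha(G)$ for the maximum weight of an independent set, and call a set which attains it \emph{optimal}. Put $d=\Delta-1$, $p=\kappa r$ and
\[
\TT(y)=p(1-y)^d,\qquad p_c(\Delta)=\frac1\Delta\Big(1+\frac1d\Big)^d<\frac e\Delta\,.
\]
The fixed point of $\TT$ loses stability at $p=p_c$. If $r=\lambda/\Delta$ and $\Delta\to\infty$, then in the variable $x=y/p$ the map $\TT$ tends to $x\mapsto e^{-\kappa\lambda x}$, which is the exponential linear map of \cite{GNS1} for a Dirac measure.

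Fix $r$ and $\mu$. A class of hosts is \emph{easy} if a polynomial time algorithm finds an optimal set of $G$ with probability $1-o(1)$ as $n\to\infty$, uniformly over the class. It is \emph{hard} if there is an $\eps>0$ with the following property: unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial time algorithm finds, for every host in the class, with probability at least $2/3$, an independent set of weight at least $(1-\eps)\alpha(G)$. The probabilities include the choice of the sample. Algorithms read the weights through their binary digits.

The main result comes in three versions.

\begin{thm}[\textbf{The $e$-cutoff, computational version}]\label{thm:e}
Let $\lambda>0$ be rational and $r=\lambda/\Delta\le1$. Consider the class of \emph{all} hosts of maximum degree at most $\Delta$.
\begin{enumerate}
\item If $\kappa\lambda<e$, the class is easy for every $\Delta\ge\Delta_0(\lambda)$.
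\item If $\kappa\lambda>e$, the class is hard for every $\Delta$.
\end{enumerate}
\end{thm}

\begin{thm}[\textbf{The cutoff at a fixed degree}]\label{thm:fixed}
Consider the class of hosts of maximum degree at most $\Delta$ and girth at least $g$.
\begin{enumerate}
\item If $p<p_c(\Delta)$, the class is easy for every $g\ge g_0(\Delta,p)$.
\item If $p>p_c(\Delta)$, the class is hard for every $g$.
\end{enumerate}
\end{thm}

\begin{thm}[\textbf{Exponential weights}]\label{thm:exp}
Take exponential weights and delete no edges. There is a constant $g_0$ such that the graphs of maximum degree at most $4$ and girth at least $g_0$ are easy. For every $g$, the graphs of maximum degree at most $5$ and girth at least $g$ are hard.
\end{thm}

The two sides of the cutoff are far apart: on one side the optimum is found exactly, on the other it cannot even be approximated within a fixed factor close to one. We do not decide the critical cases. Nor do we remove the girth assumption from the easy halves of Theorems~\ref{thm:fixed} and~\ref{thm:exp}.

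\subsection*{Independent sets with random data}
Karp and Sipser \cite{KS} showed that leaf removal almost exhausts an Erd\H{o}s--R\'enyi graph exactly when its average degree is at most $e$. For exponential weights, \cite{GNS2} established correlation decay on random $\Delta$-regular graphs for $\Delta\le4$ and on Erd\H{o}s--R\'enyi graphs of average degree at most $2e$, and showed that it fails beyond these values. The map $\TT$ also governs games on binomial Galton--Watson trees \cite{HM}. These results concern random graphs and trees, and do not address hardness.

The closest earlier work is that of Gamarnik, Goldberg and Weber \cite{GGW}, in which the graph is arbitrary and the weights are exponential. They gave an approximation scheme for $\Delta\le3$, and proved hardness of approximation for all sufficiently large $\Delta$ (see also the recent discussion in \cite{LS}). Theorem~\ref{thm:exp} lowers ``sufficiently large'' to five, and shows that five cannot be lowered on graphs of large girth. Bennett, Reichman and Shinkar \cite{BRS} proved that several hard problems stay hard after random deletion of edges, without locating a threshold.

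Several of our tools are adapted from elsewhere. The telescoping recursion is that of \cite{GGW}, which follows \cite{Weitz}. The change of variables in Proposition~\ref{prop:contraction} is in the spirit of \cite{LLY}, and the passage to small components is Beck's shattering argument \cite{Beck}. The reduction from maximum cut through random bipartite gadgets follows the plan of \cite{Sly,SlySun}. That monotonicity excludes replica symmetry breaking is an idea from the random field Ising model \cite{KRZ,Chatterjee}. The entropy inequality is of the kind found in \cite{BS,BC}.

The main work is to show that the gadget has exactly two phases, and to compute its response to an arbitrary boundary condition. There is no partition function to which moment methods could be applied, and the fluctuations caused by the random data force us to use linearly many terminals.

\subsection*{Outline of the paper}
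\begin{itemize}
\item In Section~\ref{sec:dyn} we study the recursion. It is a contraction on every tree when $p<p_c$. When $p>p_c$ it has a cycle of period two, whose value exceeds that of the fixed point.
\item In Section~\ref{sec:easy} we show that below the cutoff local reductions break the sample into components of logarithmic size.
\item In Section~\ref{sec:phases} we show that above the cutoff every nearly optimal set of a random bipartite graph is in one of two phases.
\item In Section~\ref{sec:reduction} we use the two phases to encode the maximum cut problem.
\item In Section~\ref{sec:examples} we evaluate the cutoff in examples and deduce Theorem~\ref{thm:exp}.
\end{itemize}

\section{The dynamics of the bonus recursion}\label{sec:dyn}
For a finite weighted graph $\Gamma$ define the \emph{bonus} and the \emph{threshold} of a vertex by
\[
X_v(\Gamma)=\alpha(\Gamma)-\alpha(\Gamma-v),\qquad D_v(\Gamma)=\alpha(\Gamma-v)-\alpha(\Gamma-N[v]),
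\]
where $N[v]$ is the closed neighborhood. We put $X_v(\Gamma)=0$ if $v\notin\Gamma$, and $w(S)=\sum_{v\in S}w_v$. The vertex $v$ belongs to every optimal set if and only if $w_v>D_v$, and to some optimal set if and only if $w_v\ge D_v$. If $u_1,\dots,u_k$ are the neighbors of $v$, then by telescoping
\begin{equation}\label{eq:rec}
X_v=(w_v-D_v)^+,\qquad D_v(\Gamma)=\sum_{i=1}^kX_{u_i}(\Gamma-v-u_1-\dots-u_{i-1}).
\end{equation}

\subsection*{Monotonicity properties}
A \emph{witness} is a subtree of $\Gamma$, some of whose leaves are marked as the \emph{frontier}, which contains every edge of $\Gamma$ incident to one of its other vertices. On a witness we define lower and upper \emph{messages}. If $u$ is in the frontier, $L_{u\to v}=0$ and $U_{u\to v}=\infty$. Otherwise
\begin{equation}\label{eq:LU}
L_{u\to v}=\Big(w_u-\sum_{z\sim u,\,z\ne v}U_{z\to u}\Big)^+,\qquad
U_{u\to v}=\Big(w_u-\sum_{z\sim u,\,z\ne v}L_{z\to u}\Big)^+ .
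\end{equation}
We write $L_v=\sum_{u\sim v}L_{u\to v}$ and $U_v=\sum_{u\sim v}U_{u\to v}$.

\begin{lem}\label{lem:sandwich}
For every vertex $v$ of a witness outside the frontier, $L_v\le D_v(\Gamma)\le U_v$.
\end{lem}
\begin{proof}
Induction from the frontier, using \eqref{eq:rec}, gives $L_{u\to v}\le X_u(\Gamma')\le U_{u\to v}$ for every induced subgraph $\Gamma'$ which contains the branch behind $u$ but not $v$. Now apply \eqref{eq:rec} at $v$.
\end{proof}

Let $\chi$ take the values $1,\frac12,0$ on positive numbers, at zero and on negative numbers respectively.

\begin{lem}\label{lem:mono}
Let $\Gamma$ be bipartite.
\begin{enumerate}
\item Deleting a vertex on the side of $v$ cannot increase $X_v$. Deleting a vertex on the other side cannot decrease it.
\item $\alpha(\Gamma)=\sum_vw_v\,\chi(w_v-D_v)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We use induction on the size of $\Gamma$. Deleting $v$ makes $X_v$ zero. If the deleted vertex is a neighbor of $v$, list it first in \eqref{eq:rec}. Its term disappears and the other terms do not change. In all other cases the induction hypothesis applies to each term.

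(2) From two optimal sets form two new independent sets, by taking the union on one side and the intersection on the other. The total weight is unchanged, so both are optimal. Hence one optimal set consists of the vertices with $w_v\ge D_v$ on the first side and those with $w_v>D_v$ on the second. Another is obtained by exchanging the sides. Average their weights.
\end{proof}

\subsection*{Contraction below the cutoff}
Both weight laws are memoryless. Let $W,W'$ be independent with law $\mu$, and let $a\ge0$ be an integer in the unit case and arbitrary in the exponential case. Then $\pr(W>a)$ is multiplicative in $a$, and given $W>a$ the excess $W-a$ has law $\mu$. Moreover $\pr(W>W')=1-\kappa$ and $\E\min(W,W')=\kappa$. Put $\nu_x=(1-x)\delta_0+x\mu$, and call $y=px$ the \emph{parameter} of this law. If the $X_i$ have parameters $y_i$, the $b_i$ are Bernoulli$(r)$, and all variables are independent, then $(W-\sum b_iX_i)^+$ has a law of the same form, with parameter
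\begin{equation}\label{eq:y}
y=p\prod_i(1-y_i).
\end{equation}

Suppose that the host is a tree, possibly infinite. Let $L^h_{u\to v}$ and $U^h_{u\to v}$ be the messages computed in the sampled branch behind $u$, with the frontier at distance $h$ from $u$. The first increases with $h$ and the second decreases. For $h\ge1$ their laws are of the form $\nu_x$. The upper parameters at depth $h+1$ are given by \eqref{eq:y} in terms of the lower ones at depth $h$, and conversely.

\begin{lem}\label{lem:ineq}
For $t_1,\dots,t_d\ge0$ with sum $S$ we have $\prod_i(1+t_i^2)\ge p_c(1+S^2)$.
\end{lem}
\begin{proof}
Write $1+t_i^2=\frac{d+1}d(1+a_i)$, where $a_i=(dt_i^2-1)/(d+1)$. Let $P$ be the set of indices with $a_i\ge0$ and $N$ its complement. On each of these sets $\prod(1+a_i)\ge1+\sum a_i>0$. Hence
\[
\prod_i(1+a_i)\ge\frac{(1+A)(1+B)}{(d+1)^2},\qquad A=d\sum_Pt_i^2+|N|,\quad B=|P|+d\sum_Nt_i^2 .
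\]
By Cauchy--Schwarz $AB\ge dS^2$ and $A+B\ge S^2+d$. So $(1+A)(1+B)\ge(d+1)(1+S^2)$, and the claim follows since $p_c=(d+1)^{d-1}/d^d$.
\end{proof}

\begin{prop}[\textbf{Contraction on every tree}]\label{prop:contraction}
Let $p<p_c$ and $\rho=\sqrt{p/p_c}$. On every tree host of maximum degree at most $\Delta$,
\[
\E\big(U^h_{u\to v}-L^h_{u\to v}\big)\le\pi\rho^{h-1}\qquad(h\ge1).
\]
The parameters $y_{u\to v}$ of the common limits satisfy \eqref{eq:y}, and the numbers $t=\sqrt{y/(1-y)}$ satisfy
\begin{equation}\label{eq:t}
t_{u\to v}\sum_{z\sim u,\,z\ne v}t_{z\to u}\le\rho .
\end{equation}
\end{prop}
\begin{proof}
Whenever \eqref{eq:y} holds with at most $d$ factors, Lemma~\ref{lem:ineq} gives, for $S=\sum t_i$,
\[
t^2S^2=\frac{pS^2}{\prod(1+t_i^2)-p}\le\frac{pS^2}{p_c(1+S^2)-p}\le\rho^2 .
\]
Put $y=\sin^2\vartheta$, so that $t=\tan\vartheta$. Then \eqref{eq:y} reads $\sin\vartheta=\sqrt p\prod\cos\vartheta_i$, and $\partial\vartheta/\partial\vartheta_i=-tt_i$. Thus the recursion contracts the $\sup$ norm of the angles by the factor $\rho$. At depth one all angles lie in $[0,\frac\pi2\sqrt p\,]$. Since $|y-y'|\le2\sqrt p\,|\vartheta-\vartheta'|$, the two parameters at depth $h$ differ by at most $\pi p\rho^{h-1}$. The mean of a message is its parameter divided by $p$.
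\end{proof}

\subsection*{The cycle of period two}
In the rest of this section $p>p_c$ and the host is the $\Delta$-regular tree, with sides $V^+$ and $V^-$. The root $o$ is on a uniformly random side, and $\Tree$ is its component in the sample. This is a unimodular random tree \cite{AL}. We denote the limits of the messages by $L_{u\to v}$ and $U_{u\to v}$. They satisfy \eqref{eq:LU}, and by monotone iteration their parameters $y_L=px_L$ and $y_U=px_U$ are the least and the greatest fixed points of $\TT^2$.

If $X_1,\dots,X_\Delta$ have parameter $y$, a direct computation gives, for both weight laws,
\[
\psi(y):=\E\Big[W\chi\Big(W-\sum_{i=1}^\Delta b_iX_i\Big)\Big]=(1-y)^\Delta+\frac\Delta2\,y(1-y)^d .
\]

\begin{lem}[\textbf{The cycle beats the fixed point}]\label{lem:cycle}
The map $\TT^2$ has exactly three fixed points $y_L<y_0<y_U$. The map $\TT$ fixes $y_0$ and exchanges the other two, and
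\[
\psi(y_0)<\alpha^*:=\tfrac12\big(\psi(y_L)+\psi(y_U)\big).
\]
\end{lem}
\begin{proof}
Let $y_0$ be the fixed point of $\TT$. The condition $p>p_c$ means $y_0>1/\Delta$, that is, $|\TT'(y_0)|=dy_0/(1-y_0)>1$. So $\TT^2$ has at least three fixed points. Its derivative is $d^2p^2[(1-y)(1-\TT y)]^{d-1}$, and the bracket is strictly concave, so there are at most three. Put
\[
\Psi(y)=(1-y)^\Delta+(1-\TT y)^\Delta+\frac\Delta p\,y\,\TT y .
\]
At the fixed points of $\TT^2$ we have $\Psi(y)=\psi(y)+\psi(\TT y)$. Finally $\Psi'(y)=\frac\Delta p\TT'(y)(y-\TT^2y)$, which is positive on $(y_0,y_U)$.
\end{proof}

For a sign $s\in\{+,-\}$ we define \emph{phase $s$} by
\[
D^s_v=L_v\ \text{ on }V^s,\qquad D^s_v=U_v\ \text{ on }V^{-s},\qquad X^s_v=(w_v-D^s_v)^+ .
\]
The \emph{core} is the set $\Core=\{v:L_v<w_v<U_v\}$. A \emph{factor} is a set of vertices such that the membership of $v$ is a measurable function of the tree rooted at $v$, with its weights and sides. The \emph{value} of a set $J$ is $\E[w_o\One\{o\in J\}]$.

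\begin{lem}\label{lem:J}
For each $s$ there is an independent factor $J^s$ of value at least $\alpha^*$ which is disjoint from $\Core\cap V^{-s}$.
\end{lem}
\begin{proof}
Let $M_{u\to v}$ be the upper message if $u\in V^s$ and the lower one otherwise. Then $M_{v\to u}=(w_v-D^s_v+M_{u\to v})^+$. So $w_v>D_v^s$ implies $M_{v\to u}>M_{u\to v}$, while $w_u\ge D^s_u$ implies $M_{u\to v}\ge M_{v\to u}$. Therefore the set $\{w>D^s\}$ is independent, and stays so when we add the vertices with $w=D^s$ on one side. The two choices of the side give sets of average value $\alpha^*$. Take the better one.
\end{proof}

\begin{lem}[\textbf{The core has more edges than vertices}]\label{lem:core}
Every vertex of $\Core$ has a neighbor in $\Core$. If $\deg_\Core$ denotes the degree in the subgraph induced by $\Core$, then
\[
\tfrac12\E\big[\deg_\Core(o)\One\{o\in\Core\}\big]>\pr(o\in\Core)>0 .
\]
\end{lem}
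\begin{proof}
Call $u\to v$ \emph{wide} if $L_{u\to v}<U_{u\to v}$. Let $v\in\Core$, and let $k_v$ be the number of wide edges into $v$. Since $L_v<U_v$, we have $k_v\ge1$. If $u\to v$ is wide, then $u\in\Core$. Indeed $U_{u\to v}>0$, so
\begin{align*}
w_u-L_u&=U_{u\to v}-L_{v\to u}=U_{u\to v}-(w_v-U_v+U_{u\to v})^+>0,\\
w_u-U_u&\le L_{u\to v}-U_{v\to u}=L_v-w_v<0 .
\end{align*}
Also $U_{v\to u}>0$, so $v\to u$ is wide exactly when some edge into $v$ other than $u\to v$ is wide.

Let $v$ give mass $1$ to its wide incoming edge if $k_v=1$, and mass $\frac12$ to each such edge if $k_v\ge2$. In the first case the reversed edge is not wide, so the other end gives it nothing. Thus each edge of the core receives at most $1$, and each vertex of the core gives at least $1$. With positive probability the root has three neighbors, each with $L_{u\to o}=0<U_{u\to o}$, and $w_o<U_o$. It then lies in $\Core$ and gives $\frac32$. The mass transport principle concludes the proof.
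\end{proof}

\section{Below the cutoff: an exact algorithm}\label{sec:easy}
In this section $\rho=\sqrt{p/p_c}\le\rho_0<1$. In particular $p\le\frac34$, $\Delta p\le e$ and $\Delta r\le2e$. Integers $\ell\ge3$ and $h\ge2$, depending only on $\rho_0$, will be chosen in Lemma~\ref{lem:block}. A vertex $v$ of the sample is \emph{removable} if there is a witness within distance $\ell+h$ of $v$, with $v$ outside the frontier, in which $L_v\ge w_v$.

\begin{lem}\label{lem:reduce}
Almost surely, finding an optimal set of $G$ reduces in polynomial time to finding one in an induced subgraph which contains no removable vertex of $G$.
\end{lem}
\begin{proof}
For exponential weights there are almost surely no ties. By Lemma~\ref{lem:sandwich} a removable vertex lies in no optimal set. We find all of them, by inspecting a bounded number of witnesses for each vertex, and delete them.

For unit weights we use leaf removal. While there is a vertex of degree at most one, we put it in the independent set and delete it together with its neighbor. This preserves optimality, and the graph which remains does not depend on the order of the steps \cite{KS,BG}. Let $v$ be removable, and choose a neighbor $u$ with $L_{u\to v}=1$. Every child $z$ of $u$ has $U_{z\to u}=0$, so we can choose a child of $z$ whose lower message is $1$. Continue down the witness in this way. Process the chosen vertices from the bottom up. Each is a leaf when its turn comes, and its parent is deleted with it. The last step deletes $v$.
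\end{proof}

\subsection*{Short paths}
A \emph{block} is a path $u_0,\dots,u_\ell$ in the host. Lift it to the universal cover of the host, declare its edges present, and sample the branches which leave $u_1,\dots,u_{\ell-1}$ up to distance $h$ from the path. We call this the \emph{ideal experiment}. It produces a witness whose frontier consists of $u_0$, $u_\ell$ and the vertices at distance $h$ from the path. The block is \emph{cut} if $L_{u_j}\ge w_{u_j}$ for some $0<j<\ell$. Let $q$ be the probability that it is not cut.

\begin{lem}\label{lem:block}
There are $\ell$ and $h$, depending only on $\rho_0$, such that $\sum r^\ell q\le\frac14$, where the sum is over the blocks which start at any given vertex.
\end{lem}
\begin{proof}
Write $w_j=w_{u_j}$. Let $a_j^L\le a_j^U$ be the sums of the messages which enter $u_j$ from outside the path, and let $a_j$ be their common limit as $h\to\infty$. By Proposition~\ref{prop:contraction}, $\E(a^U_j-a^L_j)\le2e\pi\rho^{h-2}$. Put $\Pi_j=\prod_z(1-y_{z\to u_j})$, the product being over the host neighbors $z$ outside the path. We claim that
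\begin{equation}\label{eq:q}
q\le8\ell\,\kappa^\ell\prod_{j=1}^{\ell-1}\Pi_j+2e\pi\ell^2\rho^{h-2}.
\end{equation}
For unit weights, a block which is not cut has $a_j^L=0$ for all $j$. Since $\pr(a_j=0)=\Pi_j$ and the $a_j$ are independent, the claim follows.

For exponential weights put $[c_\ell^L,c_\ell^U]=[0,\infty]$ and
\[
c_j^L=(w_j-a_j-c^U_{j+1})^+,\qquad c_j^U=(w_j-a_j-c^L_{j+1})^+ .
\]
If the block is not cut, then $w_j>a_j^L+L_{u_{j+1}\to u_j}$ for all $j$. This threshold differs from $a_j+c^L_{j+1}$ by at most $\sum_i(a_i^U-a_i^L)$. The weight $w_j$ is independent of both thresholds and has density at most one. So, at the price of the last term in \eqref{eq:q}, we may assume that $c_j^U>0$ for all $j$.

By downward induction each interval $(c_j^L,c_j^U)$ is then nonempty, and $z\mapsto w_j-a_j-z$ maps it into $(c^L_{j+1},c^U_{j+1})$. Hence the system
\[
z_j+z_{j+1}=w_j-a_j\qquad(0<j<\ell)
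\]
has a positive solution. Adding a multiple of $((-1)^j)_j$, we get a nonnegative solution with $z_i=0$ for some $i$. Fix $i$ and the $a_j$, and solve the system outwards from $i$. The first step in each direction gives a nonnegative value with probability $e^{-a_j}$. After a successful step the new value is again exponential, so each further step succeeds with probability $\frac12e^{-a_j}$. The total probability is at most $8\cdot2^{-\ell}\prod e^{-a_j}$. Summing over $i$ and using $\E e^{-a_j}=\Pi_j$ proves \eqref{eq:q}.

Now let $y_j$ and $t_j$ belong to the edge $u_j\to u_{j-1}$. By \eqref{eq:y}, $p\Pi_j=y_j/(1-y_{j+1})$, so
\[
p^\ell\prod_{j=1}^{\ell-1}\Pi_j=p\,\frac{1-y_1}{1-y_\ell}\prod_{j=1}^{\ell-1}t_j^2\le\frac{p^2}{(1-p)^2}\prod_{j=1}^{\ell-2}t_jt_{j+1}.
\]
We sum over $u_\ell$, then over $u_{\ell-1},\dots,u_2$ using \eqref{eq:t}, and finally over $u_1$. This gives
\[
\sum r^\ell q\le8\ell(4e)^2\rho_0^{\ell-2}+(2e)^{\ell+1}\pi\ell^2\rho_0^{h-2}.
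\]
Choose first $\ell$ and then $h$ large.
\end{proof}

\subsection*{Long paths}
Put $a=\ell+h+1$. Choose $N=O(\log\Delta)$, with a constant depending only on $\rho_0$, so that for $k=N\ell$
\begin{equation}\label{eq:N}
2^N\ge8(k+1)\Delta^{2a+2}.
\end{equation}
A host path \emph{survives} if all its edges are kept and none of its vertices is removable.

\begin{lem}\label{lem:long}
Suppose that $\Delta\ge\Delta_0(\rho_0)$, or that the girth of the host exceeds $k+2h+1$. Then the expected number of surviving paths of length $k$ which start at a given vertex is at most $2^{-N}$.
\end{lem}
\begin{proof}
Fix a host path of length $k$, condition on its edges being kept, and divide it into $N$ blocks. At the start only the vertices of the path are \emph{seen}. For one block after another we explore the sample, breadth first, from the inner vertices of the block to depth $h$. We test only those host edges which lead to vertices not yet seen. We abandon the block as soon as more than $M$ new vertices have been found, where $M$ is a constant such that $\ell h(2e)^h/M\le\frac18(2e)^{-\ell}$. Altogether at most $n_0=k+1+N(M+1)$ vertices are seen.

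Given the past, the exploration of a block can be coupled with its ideal experiment. The two agree unless the ideal experiment finds more than $M$ vertices, or keeps one of the edges which the exploration skips because they lead to seen vertices. Call the block \emph{successful} if it is not abandoned and the explored tree is cut. The conditional probability that it is not successful is at most
\[
q+\tfrac18(2e)^{-\ell}+(M+\ell)n_0r .
\]

A \emph{chord} is an untested host edge outside the path with both ends seen. Given the whole exploration, the chords are kept independently with probability $r$. The tree of a successful block is a witness in $G$, and so makes a vertex of the path removable, unless a kept chord meets one of its vertices outside the frontier. One chord can spoil at most two blocks. So if $b$ blocks are successful, the path survives with conditional probability at most $(n_0\sqrt r)^b$. It follows that the path survives with probability at most
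\[
\prod_{\text{blocks}}r^\ell\Big(q+\tfrac18(2e)^{-\ell}+\zeta\Big),\qquad\zeta=(M+\ell)n_0r+n_0\sqrt r .
\]
For large $\Delta$ we have $n_0=O(\log\Delta)$ and $r\le2e/\Delta$, so $\zeta\le\frac18(2e)^{-\ell}$. Under the girth assumption there are no skipped edges and no chords, and we may take $\zeta=0$. In both cases we sum over the blocks, from the last to the first. By Lemma~\ref{lem:block} and $\Delta r\le2e$, each sum is at most $\frac12$.
\end{proof}

\begin{prop}[\textbf{The sample shatters}]\label{prop:shatter}
Under either assumption of Lemma~\ref{lem:long}, with probability at least $1-1/n$ every component of the subgraph of $G$ induced by the vertices which are not removable has at most $C(\Delta,\rho_0)\log n$ vertices.
\end{prop}
\begin{proof}
The survival of a path is determined within host distance $a$ of it. So paths at mutual host distances greater than $2a$ survive independently.

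Let $K$ be a component. If it contains no path of length $k$, its size is bounded. Otherwise choose such a path $\gamma_1$. Given $\gamma_1,\dots,\gamma_j$, let $B$ be the set of vertices within host distance $2a$ of them. If possible, choose in $K-B$ a path $\gamma_{j+1}$ of length $k$ whose first vertex is adjacent to $B$. When this is no longer possible, every vertex of $K$ is within distance $k$ of $B$. Hence $|K|\le j(k+1)\Delta^{2a+k+2}$.

Each path after the first starts within host distance $2a+1$ of an earlier one. We record this relation by a rooted plane tree, for which there are at most $4^j$ choices. By Lemma~\ref{lem:long} and \eqref{eq:N}, the expected number of such systems of $j$ surviving paths is at most
\[
n\big(4(k+1)\Delta^{2a+2}2^{-N}\big)^j\le n2^{-j}.
\]
Take $j=\lceil2\log_2n\rceil$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:e}(1) and~\ref{thm:fixed}(1)]
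In Theorem~\ref{thm:e} we have $p/p_c\to\kappa\lambda/e<1$, so one $\rho_0$ serves all large $\Delta$. Thus Proposition~\ref{prop:shatter} applies in both theorems. We perform the reduction of Lemma~\ref{lem:reduce} and solve each remaining component by exhaustive search, in polynomial time.

For exponential weights, every comparison made is the sign of a linear form in the weights with coefficients $0,\pm1$, supported on a connected subset of the host of size $O(\log n)$. There are polynomially many such forms, and each nonzero one has density at most one. So $O(\log n)$ digits of each weight decide all comparisons with high probability.
\end{proof}

\section{Above the cutoff: the two phases of a random bipartite graph}\label{sec:phases}
From now on $p>p_c$, and in this section $r<1$. The graph $G$ has sides $V^+$ and $V^-$ with $m$ vertices each, and every vertex has $\Delta$ \emph{slots}. We match the slots of the two sides uniformly at random, keep each edge with probability $r$, and add independent weights. A slot without a kept edge is \emph{free}. Multiple edges may occur and do no harm.

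We use the standard fact that the balls of radius $\lfloor\log\log m\rfloor$ around two random vertices can be coupled, with high probability, with those in two independent copies of $\Tree$. We define $X^s_v$ on $G$ by using this ball around $v$ as a witness, and put $X_v^s=0$ if the ball is not a tree. Call a function of a rooted graph \emph{local} if it depends only on a ball of fixed radius. By Chebyshev's inequality, averages over $G$ of bounded local functions, also when multiplied by $w_v$ or $X^s_v$, converge in $L^1$ to their expectations on $\Tree$.

An independent factor $J$ can be \emph{transplanted} to $G$. We approximate it by a local rule, delete both ends of every edge inside the resulting set, and let the accuracy improve slowly with $m$. This gives independent sets $J_m$ such that, for every bounded local $\phi$,
\begin{equation}\label{eq:transplant}
\frac1{2m}\sum_{v\in J_m}w_v\phi(v)\longrightarrow\E[w_o\phi(o)\One\{o\in J\}]\quad\text{in }L^1 .
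\end{equation}

\subsection*{Optimal sets after sparse deletions}
Let $\phi$ be a local function with values in $[0,1]$. Its \emph{$\eta$-sample} $Y$ contains each vertex $v$ independently with probability $\eta\phi(v)$. We also need a small auxiliary set $Z$, independent of everything else. Put $K_m=\lfloor m^{1/3}\rfloor$. On each side, independently, choose a number uniformly from $\{0,\dots,K_m-1\}$, and put that many independent uniform vertices in $Z$. Define
\[
\tilde G=G-Y-Z,\qquad\dist_s=\frac1m\sum_v|X_v(\tilde G)-X_v^s| .
\]

\begin{prop}[\textbf{The optimum selects a phase}]\label{prop:select}
We have $\alpha(G)/2m\to\alpha^*$ in $L^1$, and for every $\phi$
\[
\lim_{\eta\to0}\limsup_{m\to\infty}\E\min_s\dist_s=0 .
\]
\end{prop}
\begin{proof}
It is enough to work along an arbitrary sequence with $m\to\infty$ and $\eta\to0$. We allow $\eta=0$.

\emph{Bonuses are stable.} Let $\Gamma$ be a bipartite graph independent of $Z$, and let $z_1,\dots,z_j$ be further independent uniform vertices on one side. Deleting them amounts to increasing by $j$ the number of points of $Z$ on that side. By Lemma~\ref{lem:mono}(1), $X_v$ is monotone in this number, and it stays in $[0,w_v]$. Averaging over the number, we get
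\begin{equation}\label{eq:stable}
\E\big[\,|X_v(\Gamma-Z-z_1-\dots-z_j)-X_v(\Gamma-Z)|\;\big|\;\Gamma\big]\le jw_v/K_m .
\end{equation}

\emph{Adding a vertex.} Let $\pi^s$ be the law, given $G$, $Y$ and $Z$, of $X_v(\tilde G)$ for the owner $v$ of a uniformly chosen free slot in $V^s$. These random measures are tight. Pass to a subsequence along which $\pi=(\pi^+,\pi^-)$ converges in law.

Fix $s$, let $o$ be uniform in $V^s$, and put $G'=G-o$. Construct $Y'$, $\tilde G'$ and $\pi'$ from $G'$, with the same $Z$ and the same uniform variables in the sampling of $Y'$ as for $Y$. Since $\phi$ is local and $\eta\to0$, with high probability $\tilde G'=\tilde G-o$ and no vertex of $N[o]$ is deleted. By \eqref{eq:stable} with $z_1=o$, the distance between $\pi$ and $\pi'$ tends to zero in probability.

A given partial matching of the slots with $E$ edges has probability
\[
r^E(1-r)^{\Delta m-E}\,\frac{(\Delta m-E)!}{(\Delta m)!}\,.
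\]
It follows that, given $G'$, the indicators $b_1,\dots,b_\Delta$ that the slots of $o$ are occupied are independent Bernoulli$(r)$, and their partners are distinct uniformly chosen free slots of $G'$ in $V^{-s}$. With high probability there are at least $(1-r)\Delta m/2$ such slots. So the neighbors $u_i$ of $o$ can be coupled with independent vertices whose law has density at most $2/(1-r)$ with respect to the uniform one, and does not depend on $Z$. By \eqref{eq:rec} and \eqref{eq:stable}, $D_o(\tilde G)-\sum_ib_iX_{u_i}(\tilde G')\to0$ in probability. We conclude that
\begin{equation}\label{eq:joint}
\big(\pi,\,w_o,\,(b_i),\,D_o(\tilde G)\big)\ \Longrightarrow\ \Big(\pi,\,W,\,(b_i),\,\sum_ib_iX_i\Big).
\end{equation}
On the right, given $\pi$, the variables $W$, $b_i$, $X_i$ are independent and $X_i$ has law $\pi^{-s}$.

\emph{The limit is a fixed point of $\TT^2$.} Let $f$ and $F$ be bounded and continuous. Apply \eqref{eq:joint} to $\frac1\Delta\sum_i(1-b_i)f(X_o(\tilde G))F(\pi)$. Averaging over $o$ first, we see that its expectation tends to $(1-r)\E[\pi^s(f)F(\pi)]$. Hence in the limit $\pi^s$ is almost surely the law of $(W-\sum_{i=1}^db_iX_i)^+$. Any such law is of the form $\nu_x$. By \eqref{eq:y} the two parameters satisfy $y^s=\TT y^{-s}$.

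\emph{The limit is not $y_0$.} Lemma~\ref{lem:mono}(2) and \eqref{eq:joint} give
\[
\E\alpha(\tilde G)/2m\to\tfrac12\E[\psi(y^+)+\psi(y^-)] .
\]
The jump of $\chi$ does no harm, since $W$ has a density in the exponential case and all variables are integers in the unit case. By Lemma~\ref{lem:cycle} the limit is at most $\alpha^*$, and it is smaller if $\pr(y^+=y_0)>0$. On the other hand $\E w(Y\cup Z)=o(m)$, and transplanting $J^+$ gives $\E(\alpha^*-\alpha(G)/2m)^+\to0$. This proves the first assertion. It also shows that almost surely $(y^s,y^{-s})=(y_U,y_L)$ for one sign $s$, which we call the selected sign.

\emph{Individual bonuses.} Let $A_s$ be the event that $\int\min(x,1)\,d\pi^s$ exceeds the same integral for $\pi^{-s}$. In the limit it is the event that $s$ is selected. For $o$ uniform on either side, \eqref{eq:joint} and the law of large numbers for $X^s$ give $\E[(X_o(\tilde G)-X^s_o)\One_{A_s}]\to0$. A ball of any fixed radius around $o$ is, with high probability, a tree without deleted vertices. So by Lemma~\ref{lem:sandwich} the positive part of $X_o(\tilde G)-X_o^s$ tends to zero in $L^1$ if $o\in V^s$, and the negative part does if $o\in V^{-s}$. Therefore $\E[\dist_s\One_{A_s}]\to0$ for both signs.
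\end{proof}

By transplanting, every independent factor has value at most $\alpha^*$. In particular $J^+$ and $J^-$ have value exactly $\alpha^*$.

\begin{lem}[\textbf{Optimal factors}]\label{lem:factor}
Let $J$ be an independent factor of value $\alpha^*$. Then there is a sign $s$ such that almost surely $J\supset\{v:X_v^s>0\}$.
\end{lem}
\begin{proof}
Given $\eps>0$, choose a local $\phi$ with values in $\{0,1\}$ such that $\E[w_o|\phi(o)-\One\{o\notin J\}|]\le\eps$. Let $Y$ be its $\eta$-sample. The transplanted set $J_m$ loses little when $Y$ is deleted. By \eqref{eq:transplant},
\[
\E[\alpha(G-Z)-\alpha(\tilde G)]\le2m\eta\eps+o(m).
\]
The derivative of the left side with respect to $\eta$ is
\[
\E\sum_v\phi(v)X_v\big(G-Z-(Y\setminus v)\big)\ge\E\sum_v\phi(v)X_v(\tilde G).
\]
This is at least $2m\min_s\E[\phi(o)X_o^s]-m\,\E\min_s\dist_s-o(m)$. Integrate from $0$ to $\eta$, and let $m\to\infty$ and then $\eta\to0$. Proposition~\ref{prop:select} gives $\min_s\E[\phi(o)X_o^s]\le\eps$. Hence $\min_s\E[X^s_o\One\{o\notin J\}]\le2\eps$, and $\eps$ is arbitrary.
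\end{proof}

\subsection*{Nearly optimal sets}
On the tree, different infinite components of the core can be put in different phases. To exclude this on $G$ we count.

Fix a resolution $R$, and let $\bar w=\min(R,2^{-R}\lfloor2^Rw\rfloor)$. All directed edges have the same $0$-type. The $(j+1)$-type of $u\to v$ consists of the side of $u$, the number $\bar w_u$, and the multiset of the $j$-types of the other edges into $u$. The \emph{type} of an edge is the pair of the $R$-types of its two directions. The \emph{type} of a vertex $v$ consists of its side, $\bar w_v$, and the multiset of the $R$-types of the edges into it. There are finitely many types. On $\Tree$, as $R\to\infty$, they generate increasing $\sigma$-fields which exhaust the weighted tree rooted at a vertex, respectively at an edge.

Let $n_{\mathsf v}$ and $n_{\mathsf e}$ be the numbers of vertices of type $\mathsf v$ and of edges of type $\mathsf e$. For a labeling $\sigma$ of the vertices by $0$ and $1$, let $\Ent_{\mathsf v}$ be the entropy of the label of a uniform vertex of type $\mathsf v$. Let $\Inf_{\mathsf e}$ be the mutual information of the labels at the two ends of a uniform edge of type $\mathsf e$.

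\begin{lem}\label{lem:entropy}
For fixed $R$, with high probability every labeling of $G$ satisfies
\[
\sum_{\mathsf e}n_{\mathsf e}\Inf_{\mathsf e}\le\sum_{\mathsf v}n_{\mathsf v}\Ent_{\mathsf v}+\sqrt m .
\]
\end{lem}
\begin{proof}
Mark every occupied slot with the type of its edge, and condition on the weights and on these marks. They determine the types of the vertices. By induction on $j$, any pairing of the occupied slots which joins equal marks reproduces all the $j$-types, $j\le R$, and hence the marks. So the conditional law of $G$ is given by independent uniform matchings, one for each edge type.

Prescribe the number of ones in every vertex type and the $2\times2$ table of labels in every edge type. There are polynomially many ways to do this. At most $\exp\sum n_{\mathsf v}\Ent_{\mathsf v}$ labelings have the prescribed numbers. For each of them the tables have independent hypergeometric laws. By Stirling's formula they take the prescribed values with probability at most $m^{O(1)}\exp(-\sum n_{\mathsf e}\Inf_{\mathsf e})$. A union bound finishes the proof.
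\end{proof}

Let $\Core_R$ be the set of vertices whose type gives the event $o\in\Core$ a conditional probability greater than $\frac12$. This local definition applies both to $\Tree$ and to $G$. By martingale convergence,
\[
\eps_R:=\E\big[(1+w_o)\One\{o\in\Core\triangle\Core_R\}\big]\to0 .
\]

\begin{prop}[\textbf{There are only two phases}]\label{prop:two}
Let $\delta>\eps_R$. There is an $\eps>0$ such that, with high probability, every independent set $I$ of $G$ with $w(I)\ge\alpha(G)-\eps m$ satisfies
\[
\min_s w(I\cap\Core_R\cap V^{-s})\le2\delta m .
\]
\end{prop}
\begin{proof}
Suppose not. By a diagonal choice there are deterministic graphs with $m\to\infty$, and independent sets in them of weight $2m(\alpha^*+o(1))$, which violate the conclusion. We may require that the frequencies of types converge at every resolution to those of $\Tree$, that the averages of $w_v^2$ are bounded, and that the inequality of Lemma~\ref{lem:entropy} eventually holds at every resolution. Pass to a local weak limit. It is a unimodular pair $(\Tree,I)$, where $I$ is an independent set of value $\alpha^*$ and
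\begin{equation}\label{eq:contra}
\E[w_o\One\{o\in I\cap\Core\cap V^{-s}\}]\ge\delta-\eps_R>0\qquad\text{for both signs }s .
\end{equation}

Let $q_v$ be the conditional probability that $v\in I$, given the tree rooted at $v$. By unimodularity, the conditional probabilities for the two ends of an edge, given the tree rooted at that edge, are $q_u$ and $q_v$. In particular $q_u+q_v\le1$. So for $z\in(0,1)$ the set
\[
J_z=\{v\in V^+:q_v>z\}\cup\{v\in V^-:q_v\ge1-z\}
\]
is an independent factor, and $\int_0^1\One\{v\in J_z\}\,dz=q_v$. The values of the $J_z$ are at most $\alpha^*$ and their average is $\alpha^*$. Hence Lemma~\ref{lem:factor} applies to almost every $J_z$ and gives a sign $s(z)$. Such a $J_z$ contains $\Core\cap V^{s(z)}$. Since every vertex of the core has a neighbor in the core, it contains no other vertex of the core. Let $\tau$ be the measure of $\{z:s(z)=+\}$. Then
\[
q_v=\tau\ \text{ on }\Core\cap V^+,\qquad q_v=1-\tau\ \text{ on }\Core\cap V^- .
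\]
Consequently $I$ contains exactly one end of every edge of the core.

Apply Lemma~\ref{lem:entropy}, at resolution $R''$, to the indicator of $I\cap\Core_{R'}$. Let $m\to\infty$, then $R''\to\infty$, and then $R'\to\infty$. The conditional laws converge, and entropy is continuous on a finite alphabet. So the inequality holds for the indicator of $I\cap\Core$, conditionally on the whole tree. Let $\mathrm h$ be the binary entropy function. A vertex contributes $\mathrm h(\tau)$ if it lies in the core and $0$ otherwise. An edge of the core contributes $\mathrm h(\tau)$, and the other edges contribute nonnegative amounts. Therefore
\[
\mathrm h(\tau)\cdot\tfrac12\E[\deg_\Core(o)\One\{o\in\Core\}]\le\mathrm h(\tau)\,\pr(o\in\Core).
\]
By Lemma~\ref{lem:core}, $\tau$ is $0$ or $1$. This contradicts \eqref{eq:contra}.
\end{proof}

\section{The reduction from maximum cut}\label{sec:reduction}
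\subsection*{The response of a gadget}
We keep the setting of Section~\ref{sec:phases}. Let the set $\Theta$ of \emph{terminals} contain every vertex independently with probability $\theta$. Write $X^s(S)=\sum_{v\in S}X^s_v$, and define
\[
\err=\max_{S\subset\Theta}\Big|\alpha(G)-\alpha(G-S)-\min_sX^s(S)\Big| .
\]

\begin{prop}[\textbf{The gadget behaves as a single spin}]\label{prop:response}
\[
\lim_{\theta\to0}\limsup_{m\to\infty}\frac{\E\err}{\theta m}=0 .
\]
\end{prop}
\begin{proof}
Fix $\eps\in(0,\frac12)$, and let $c=\E[X_o^-\One\{o\in\Core\cap V^-\}]\in(0,1)$. Put $K=1/(c\eps)$ and choose $R$ with $K\eps_R\le c\eps$. Let $Y^s$ contain every vertex of $\Core_R\cap V^{-s}$ with probability $K\theta$, independently of each other and of $\Theta$. In this proof $o(1)$ refers to $m\to\infty$ followed by $\theta\to0$, and the constants in $O(\cdot)$ are absolute. Transplanting $J^s$, which avoids $\Core\cap V^{-s}$, we get
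\begin{equation}\label{eq:free}
\E[\alpha(G)-\alpha(G-Y^s-Z)]\le(2K\eps_R+o(1))\theta m\le(2\eps+o(1))\theta m .
\end{equation}

\emph{Deleting $Y^+$ enforces the phase $+$.} Among the subsets of $\Theta$, the one whose deletion is least favorable to this phase is $\Theta^+=\Theta\cap V^+$. Put $\tilde G=G-Y^+-\Theta^+-Z$. The set $Y^+\cup\Theta^+$ is the $K\theta$-sample of a fixed local function, so Proposition~\ref{prop:select} applies. Let $\beta=\pr(\dist_-<\dist_+)$.

Delete the vertices of $Y^+$ one at a time. They lie on one side, so by Lemma~\ref{lem:mono}(1) each costs at least as much as it would if it were deleted last. Hence
\[
\E[\alpha(G-\Theta^+-Z)-\alpha(\tilde G)]\ge K\theta\,\E\sum_{v\in\Core_R\cap V^-}X_v(\tilde G)\ge K\theta m\,(c\beta-o(1)).
\]
By \eqref{eq:free} and $\E w(\Theta^+)=\theta m$, the left side is at most $(2+o(1))\theta m$. Thus $\beta\le2\eps+o(1)$, and so $\E\dist_+=O(\eps)+o(1)$.

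\emph{The response in an enforced phase.} Let $v\in\Theta$ and $S'\subset\Theta\setminus v$, and put $\Gamma=G-Y^+-Z-S'$. Let $\tilde G_v$ be defined as $\tilde G$, with $\Theta\setminus v$ in place of $\Theta$. By Lemma~\ref{lem:mono}(1),
\[
X_v(\Gamma)\ge X_v(\tilde G_v)\ \text{ if }v\in V^+,\qquad X_v(\Gamma)\le X_v(\tilde G_v)\ \text{ if }v\in V^- .
\]
For a bound in the opposite direction we use Lemma~\ref{lem:sandwich} on a ball of large fixed radius around $v$, provided that it is a tree and misses $Y^+\cup Z\cup(\Theta\setminus v)$. Otherwise we use $0\le X_v\le w_v$. Neither bound depends on $S'$, or on whether $v\in\Theta$. For a uniformly random $v$, both are within $O(\eps)+o(1)$ of $X_v^+$ in $L^1$.

Now delete the vertices of a set $S\subset\Theta$ one at a time, and use \eqref{eq:free}. For $s=+$, and by symmetry for $s=-$, we obtain
\begin{equation}\label{eq:forced}
\E\max_{S\subset\Theta}\big|\alpha(G)-\alpha(G-Y^s-Z-S)-X^s(S)\big|\le(O(\eps)+o(1))\theta m .
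\end{equation}
Since $\alpha(G-S)\ge\alpha(G-Y^s-Z-S)$ for both signs, this gives the required lower bound on $\alpha(G-S)$, uniformly in $S$.

\emph{The upper bound.} Choose, as functions of $G$ and $\Theta$, a set $S\subset\Theta$ which maximizes $\alpha(G-S)+\min_sX^s(S)$ and an optimal set $I$ of $G-S$. With high probability $w(I)\ge\alpha(G)-w(\Theta)\ge\alpha(G)-3\theta m$. For small $\theta$, Proposition~\ref{prop:two} with $\delta=\eps/K$ shows that with high probability there is a sign $s$ such that $w(I\cap\Core_R\cap V^{-s})\le2\eps m/K$. The sets $Y^\pm$ are sampled independently of this choice. So $\E w(I\cap Y^s)\le(2\eps+o(1))\theta m$. Finally
\[
\alpha(G-S)\le\alpha(G-Y^s-Z-S)+w(I\cap Y^s)+w(Z),
\]
and \eqref{eq:forced} completes the proof.
\end{proof}

\subsection*{Connecting the gadgets}
We use the APX-hardness of maximum cut in cubic graphs \cite{AK}. There is a $\gamma\in(0,1)$ such that it is NP-hard to approximate the maximum cut $\operatorname{mc}(Q)$ of a cubic graph $Q$ with $N$ vertices within an additive error $\gamma N$.

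\begin{proof}[Proof of Theorems~\ref{thm:fixed}(2) and~\ref{thm:e}(2)]
If $\kappa\lambda>e$, then $p>e/\Delta>p_c$. So it is enough to prove Theorem~\ref{thm:fixed}(2). Here $r=1$ is allowed. Choose a rational $r_0<1$ with $\kappa rr_0>p_c$. We use the previous results, and the numbers $x_L<x_U$ and $\alpha^*$, for the retention probability $rr_0$. Let $\eps$ be small. We then choose $\theta$ small and $m$ large, depending on $\eps$ and $g$ but not on $Q$. Put $t=\lfloor\theta m/6\rfloor$.

\emph{The host.} For every vertex $i$ of $Q$ construct an independent gadget, by matching the slots of two sides of size $m$ uniformly and keeping each edge with probability $r_0$. On each side designate in advance $3t$ vertices as \emph{ports}. For every edge $ij$ of $Q$ and each sign $s$, pair $t$ ports on the side $V^s$ of gadget $i$ with $t$ ports on the \emph{same} side of gadget $j$, using every port once. Join two paired ports by a \emph{link} if the first slots of both are free. The maximum degree is at most $\Delta$.

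Next delete every gadget edge which lies on a cycle of length less than $g$ inside its gadget, including multiple edges. Delete also every link which has an end within distance $g$, inside its gadget, of another port. The resulting host is simple and has girth at least $g$. The expected number of deleted edges is at most $N(\Delta^{g+1}\theta^2m+O(1))$. Each of them changes the optimum of the sample by at most the weight of one of its ends. The total expected change is at most $\eps\theta mN$, so we may compute as if these edges had not been deleted.

\emph{The optimum.} Let $G_Q$ be the sample, and $G_i$ its part in gadget $i$. The $G_i$ are independent copies of the graph of Section~\ref{sec:phases}. An independent set has to avoid one end of every kept link. Hence
\[
\alpha(G_Q)=\max\sum_i\alpha(G_i-S_i),
\]
where the maximum is over the choices of one end of each kept link, and $S_i$ is the set of chosen ends in gadget $i$. By symmetry the ports of a gadget may be taken uniformly at random, and then with high probability they can be coupled inside $\Theta$. By Proposition~\ref{prop:response}, up to an expected error $\eps\theta mN$,
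\[
\alpha(G_Q)=\sum_i\alpha(G_i)-\min_{(s_i)\in\{+,-\}^N}\ \sum_{ij\in Q}\ \sum_{vv'}\min\big(X_v^{s_i},X_{v'}^{s_j}\big),
\]
where the last sum is over the kept links between gadgets $i$ and $j$.

A given pair of ports carries a kept link with probability $(1-r_0)^2r$. Given this, each of the two ports has $d$ other slots. So $X_v^s$ has asymptotically the law $\nu_{x_U}$ if $v\in V^s$ and $\nu_{x_L}$ otherwise, independently for the two ports. Two independent variables with laws $\nu_x$ and $\nu_{x'}$ have expected minimum $\kappa xx'$. Put $\omega=(1-r_0)^2r\kappa$. By the law of large numbers the last sum equals, up to $o(m)$ in $L^1$,
\[
t\omega\,(x_U^2+x_L^2)\ \text{ if }s_i=s_j,\qquad 2t\omega\,x_Ux_L\ \text{ if }s_i\ne s_j .
\]
Also $\alpha(G_i)=2m\alpha^*+o(m)$ in $L^1$. Therefore, for large $m$,
\[
\E\big|\alpha(G_Q)-AN-B\operatorname{mc}(Q)\big|\le3\eps\theta mN,
\]
where
\[
A=2m\alpha^*-\tfrac32t\omega(x_U^2+x_L^2),\qquad B=t\omega(x_U-x_L)^2 .
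\]

\emph{Conclusion.} The ratio $B/\theta m$ is bounded below by a positive constant which does not depend on $\eps$. Choose $\eps$ so small that, by Markov's inequality, the error is at most $\gamma BN/3$ with probability at least $0.9$. On this event $\alpha(G_Q)\le4mN$. An independent set of weight at least $(1-\eps_0)\alpha(G_Q)$, where $\eps_0=\gamma B/12m$, then determines $\operatorname{mc}(Q)$ within $\gamma N$.

The numbers $m$ and $\eps_0$ are constants, and sufficiently accurate rational approximations of $A$ and $B$ can be built into the reduction. The host and its sample can be generated in randomized polynomial time. An algorithm which finds such a set with probability $2/3$ therefore approximates $\operatorname{mc}(Q)$ with probability at least $2/3-0.1>1/2$. Taking the median of repeated runs gives $\mathrm{NP}\subset\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

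\section{Examples}\label{sec:examples}
\subsection*{Unit weights}
Here $p=r$. On hosts of large girth the problem turns from easy to hard when the fraction of kept edges passes
\[
p_c(3)=\frac34,\qquad p_c(4)=\frac{16}{27},\qquad p_c(5)=\frac{125}{256},\qquad p_c(\Delta)=\frac{\Delta^{\Delta-2}}{(\Delta-1)^{\Delta-1}}\,.
\]
These values exceed the percolation threshold $1/(\Delta-1)$ of the tree. So the easy regime includes samples with a giant component.

\begin{rem}
For unit weights Proposition~\ref{prop:shatter} is also a structural extension of the theorem of Karp and Sipser. If $\lambda<e$ and $\Delta$ is large, then in every host of maximum degree $\Delta$, sampled with probability $\lambda/\Delta$, leaf removal leaves with high probability only components of size $O(\log n)$.\qed
\end{rem}

\subsection*{Exponential weights}
Here $p=r/2$, so for large $\Delta$ the threshold is $\lambda=2e$. This is the value found in \cite{GNS2} for correlation decay on Erd\H{o}s--R\'enyi graphs.

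\begin{proof}[Proof of Theorem~\ref{thm:exp}]
When no edges are deleted, $p=\frac12$. Since
\[
p_c(5)=\frac{125}{256}<\frac12<\frac{16}{27}=p_c(4),
\]
both statements follow from Theorem~\ref{thm:fixed}.
\end{proof}

\begin{rem}
At a fixed degree the girth assumption is used only in Lemma~\ref{lem:long}. Short cycles make the branches leaving a path dependent, and we do not know whether this can lower the threshold. In particular the case of exponential weights on all graphs of maximum degree four remains open.\qed
\end{rem}

\end{document}
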